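\documentclass[12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{\textsc{Theorem}}
\newtheorem{lemma}{\textsc{Lemma}}
\newtheorem{proposition}{\textsc{Proposition}}
\DeclareMathOperator*{\argmax}{arg\,max}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\term}[1]{\textbf{\textit{#1}}}
\allowdisplaybreaks

\title{Costly Learning Makes Screening One-Dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A buyer who does not know his values for several goods may acquire any signal, at a smooth cost such as mutual information. At the same time, a monopolist chooses any selling mechanism. We show that an equilibrium exists and that every equilibrium has \term{one-dimensional learning}: whatever the prior and the number of goods, the buyer's posteriors lie on a single curve, a \term{ladder}, which solves a differential equation. The result allows for non-additive values, production costs, and mixed strategies. With additive values, purchases are nested whenever the menu has no bundle surcharges, and demand stays one-dimensional as learning costs vanish. With several buyers, every equilibrium auction allocates each good by Myerson's rule.
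\end{abstract}

\section{Introduction}

A consumer who meets a new line of products can investigate them one at a time, against each other, or as a package. What he finds out becomes the private information that the seller must screen, and how she screens decides what is worth finding out. Much depends on where this loop settles. If his information ends up one-dimensional, the seller can use the methods of \citet{M81}. If not, she faces multidimensional screening, whose solutions can be arbitrarily complicated. How many dimensions does demand have in equilibrium?

\citet{PY} study this loop when the buyer is restricted to a single linear signal of elliptically distributed values. They find that every pure equilibrium has comonotonic types (\emph{vertical learning}) and is equivalent to one with a nested menu (\emph{nested bundling}). In their model, the dimension of demand is one by assumption. They point out that lifting this restriction appears to put a description of all equilibria out of reach.

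In this paper, we lift the restriction and describe all equilibria. As in their model, the buyer chooses a signal and the seller simultaneously chooses a mechanism. Our buyer may choose \emph{any} signal, at a cost that is smooth and strictly convex in his posterior. The prior is essentially arbitrary, values need not be additive, and production may be costly.

Our main result (Theorem~\ref{thm:main}) is that an equilibrium exists and that, in every equilibrium, everything the buyer learns is summarized by one exponentially distributed number $T$. His posterior, his purchase, and his payment trace a single curve as $T$ rises. His vector of expected values $\theta(t)$ has virtual value $\theta(t)-\dot\theta(t)$, and the allocation maximizes virtual surplus point by point. One-dimensional private information is thus a consequence of equilibrium.

\paragraph{Illustrative Example.} Let a good be worth $1$ with probability $(1+\ln 2)/4$ and $0$ otherwise, and let a signal cost $1/\ln 3$ times its mutual information with the value. There is an equilibrium of the kind found by \citet{RRS}. The buyer's expected value is $\min\{e^T/4,\,1/2\}$. The seller draws a price from $[1/4,1/2]$ with distribution function $\log_3\frac{3p}{1-p}$, and earns $1/4$.

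Now take two such goods with independent values. The natural guess is two independent copies of this equilibrium, which makes demand two-dimensional. The buyer would indeed be best responding, but the seller would not. If she offers only the bundle, at price $3/4$, she sells whenever either expected value equals $1/2$. This has probability $3/4$, so she earns at least $9/16>1/2$.

There is instead an equilibrium in which she offers only the bundle, at a random price, and the buyer's signal depends only on $v_1+v_2$ (Proposition~\ref{prop:tier}). By Theorem~\ref{thm:main}, any other equilibrium also has its posteriors on a curve. \qed

\medskip

Two forces drive the general result. First, a buyer who pays for information never keeps apart two posteriors that lead to the same purchase, and never stops learning at a posterior where he is indifferent. Each type therefore strictly prefers his own option, and only one type is held to his outside option. Second, this leaves the seller a great deal of slack. We construct a curve that starts at the bottom type, and a menu that lets the buyer mix his old purchase with a point on the curve, for a fee or a rebate. A suitable choice of fees is strictly profitable unless the types already lie on the curve with exactly the exponential distribution.

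The characterization tells us which conclusions of \citet{PY} survive flexible learning. Purchases are nested whenever the menu has no bundle surcharges (Proposition~\ref{prop:nested}). Under their assumption of a common correlation, and with high entropy costs, generically every equilibrium is nested. Learning is then vertical if the correlation is positive, but not if it is negative (Proposition~\ref{prop:vertical}). Demand remains one-dimensional as learning costs vanish (Proposition~\ref{prop:limit}). Finally, the characterization extends to auctions of many goods to many buyers (Theorem~\ref{thm:auction}), a problem with no known general solution when information is exogenous.

\subsection{Related Literature}

With exogenous multidimensional types, optimal mechanisms are known to be complex \citep{RC,MV07,DDT,HN}. One-dimensional types make the problem tractable \citep{Y25}. \citet{PY} give a learning foundation for ordered types, and theirs is the closest model to ours. They allow richer signals in their Section 5.2, but there they construct particular equilibria, exclude types on a decreasing line, or leave full learning as a possibility.

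The other closest paper is \citet{RRS}, who study the same timing with flexible learning and one good. They show that costly learning produces truncated Pareto types. With one good, the question of dimension does not arise. Our ladder extends their Pareto distribution to many goods, under a different class of costs. \citet{M22} and \citet{MRT} let the seller of a single product move first, and \citet{LY} let both sides learn about a single good. Our description of the buyer's best response (Lemma~\ref{lem:buyer}) is a version of the Lagrangian lemma of \citet{CDL}; see also \citet{MM} and the cost-compensating allocations of \citet{MRT}.

Related distributions appear when information is chosen to help the buyer or to hurt the seller \citep{RS,DR}. In particular, \citet{BD} bound worst-case revenue using independent one-dimensional signals of exponential type, and their informational virtual objective has the same form as our virtual surplus. There, the signals are chosen by an adversary. Here, the buyer chooses them for his own use, and they are the only possibility. In auctions, \citet{CDW} show that optimal mechanisms maximize some virtual welfare, and \citet{KSTZ} reduce the problem to that of a monopolist with a convex cost. We use a reduction of the latter kind.

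Our technical contribution is the deviation in Lemma~\ref{lem:seller}. It turns the doubling of variables used for viscosity solutions \citep{CIL} into a selling mechanism. We construct ladders by the implicit scheme familiar from gradient flows \citep{B73}.

\paragraph{Overview.} Section~\ref{sec:model} sets out the model. Section~\ref{sec:main} states the main result and its implications for bundling. Section~\ref{sec:proof} proves it. Section~\ref{sec:disc} treats vanishing costs and auctions, and Section~\ref{sec:concl} concludes. Appendix~\ref{app} contains the remaining proofs.

\section{Model}\label{sec:model}

A seller (she) faces a buyer (he). The set of \term{allocations} $X\subset\R^K$ is compact and convex and contains $0$. If the buyer has values $v\in\R^K$ and pays $p$ for $x$, he gets $v\cdot x-p$ and the seller gets $p-\gamma(x)$. The production cost $\gamma:X\to\R_+$ is continuous and convex, with $\gamma(0)=0$. The prior $F$ has mean $\mu$ and compact support $V$, which is not contained in a hyperplane.

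The \term{bundling model} is the case $X=[0,1]^K$, $\gamma=0$, $V\subset\R^K_+$, which is the setting of \citet{PY}. Taking $X$ to be a simplex gives unit demand or, with one coordinate per bundle, non-additive values. Strictly convex $\gamma$ gives the setting of \citet{RC}.

\paragraph{Learning technology.} A \term{signal} is any distribution of posteriors $q\in\Delta(V)$ that averages to $F$. It costs $\E[c(q)]$. The buyer's \term{type} is his posterior mean $\theta=\int v\,dq$. We assume one of the following.
\begin{itemize}
\item[(C1)] The prior is arbitrary, and $c(q)=\int\varphi(dq/dF)\,dF$, with $c(q)=\infty$ unless $q\ll F$. Here $\varphi\ge0=\varphi(1)$ is $C^3$ on $(0,\infty)$, $\varphi''>0$, $\varphi'$ has range $\R$, and $\varphi(0):=\varphi(0+)$.
\item[(C2)] $V$ is finite, and $c\ge 0=c(F)$ is convex and lower semicontinuous. On the interior of $\Delta(V)$ it is $C^3$ with positive definite Hessian, and the norm of its gradient tends to infinity at the boundary.
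\end{itemize}
The leading case is the \term{entropy cost}, $\kappa$ times mutual information. It is (C1) with $\varphi(r)=\kappa(r\ln r-r+1)$.

\paragraph{Strategies and solution concept.} The seller chooses a \term{menu}, a compact set $M\subset X\times\R$ containing $(0,0)$. Its indirect utility is $U(\theta):=\max_{(x,p)\in M}\{\theta\cdot x-p\}$. The buyer simultaneously chooses a signal. He then sees its realization and the menu, and buys. A \term{plan} for $M$ is a joint distribution $P$ of $(q,x,p)$ with $(x,p)\in M$ and $\E[q]=F$.

A pair $(M,P)$ is an \term{equilibrium} if $P$ maximizes $\E[\theta\cdot x-p-c(q)]$ among plans for $M$, and no menu earns more than $\E[p-\gamma(x)]$ against the type distribution induced by $P$. In a deviation, ties are broken in the seller's favor. Two equilibria are \term{outcome-equivalent} if they have the same plan.

This definition covers mixed strategies. A mixture of signals is a signal with the same cost. If the seller randomizes, replace her strategy by the menu of all expectations of measurable selections from the realized menus.\footnote{Prices can be taken uniformly bounded, so this set is compact \citep{A65}.} The buyer's problem is unchanged, and her profit does not fall because $\gamma$ is convex. So every mixed equilibrium corresponds to a pure one with the same signal and the same expected purchase at each posterior.

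\section{Main Result}\label{sec:main}

\paragraph{Shadow Prices and Ladders.} For a continuous $\lambda:V\to\R$, define the \term{shadow price schedule}
\begin{equation}\label{eq:shadow}
\Lambda(x):=\max_{q\in\Delta(V)}\Big\{\int\big(v\cdot x-\lambda(v)\big)\,dq-c(q)\Big\}.
\end{equation}
The function $\lambda$ is a multiplier on the constraint that posteriors average to the prior. The maximizer $q_\lambda(x)$ is unique, its mean is $\nabla\Lambda(x)$, and $\Lambda$ is $C^3$ with positive definite Hessian (Lemma~\ref{lem:reg}). With the entropy cost, $\Lambda(x)=\kappa\ln\int e^{(v\cdot x-\lambda(v))/\kappa}dF$, and its Hessian is the covariance matrix of $q_\lambda(x)$ divided by $\kappa$.

A \term{path} is a locally absolutely continuous function $x:[0,\infty)\to X$ with $x(0)=0$ and $\dot x$ square integrable. Its types and \term{virtual values} are
\[
\theta(t):=\nabla\Lambda(x(t)),\qquad \psi(t):=\theta(t)-\dot\theta(t).
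\]
A path is a \term{ladder} if
\begin{equation}\label{eq:L}
x(t)\in\argmax_{y\in X}\big\{\psi(t)\cdot y-\gamma(y)\big\}\quad\text{for almost every } t. \tag{L}
\end{equation}
Each $\Lambda$ has exactly one ladder (Lemma~\ref{lem:ladder}). Throughout, $T$ is exponential with mean one. Its hazard rate is one, so $\psi$ is the usual virtual value.

\begin{theorem}\label{thm:main}
An equilibrium exists. A menu $M$ and a plan $P$ for $M$ form an equilibrium if and only if, for some continuous $\lambda$ with $\Lambda(0)=0$,
\begin{itemize}
\item[(i)] $p\ge\Lambda(x)$ for every $(x,p)\in M$; and
\item[(ii)] $P$ is the law of $\big(q_\lambda(x(T)),\,x(T),\,\Lambda(x(T))\big)$, where $x(\cdot)$ is the ladder of $\Lambda$.
\end{itemize}
In particular, in every equilibrium the buyer's posteriors lie on a single curve. The seller's profit from a type strictly increases along this curve.
\end{theorem}

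Finding an equilibrium thus reduces to choosing $\lambda$ so that $\E[q_\lambda(x(T))]=F$. If $V$ is finite, this is a system of $|V|-1$ equations in as many unknowns.

The collapse to one dimension does not come from the cost function alone. In the illustrative example, the same buyer acquires a two-dimensional signal against separate sales.

Linear signals also reappear. With the entropy cost, the likelihood ratio between positions $t$ and $t'$ depends on $v$ only through $(x(t)-x(t'))\cdot v$. So the buyer locally uses a linear signal with weights $\dot x(t)$, and these weights may turn as he climbs.

\paragraph{Learning and Tiering.} The rest of this section concerns the bundling model.

\begin{proposition}\label{prop:tier}
In every equilibrium, the ladder reaches the grand bundle $\one$ in finite time and stays there. For almost every $t$ and each good $k$,
\[
x_k(t)<1\ \Longrightarrow\ \tfrac{d}{dt}\ln\theta_k(t)\ge1,\qquad
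x_k(t)>0\ \Longrightarrow\ \tfrac{d}{dt}\ln\theta_k(t)\le1 .
\]
If $F$ and $c$ are invariant under permutations of the goods, then in some equilibrium the seller offers only lotteries over the grand bundle and nothing.
\end{proposition}

So the buyer's expected value rises for every good that he does not already receive for sure. The values of all partly allocated goods rise at the same proportional rate. If $x_i(t)>x_j(t)$, then $\ln\theta_j$ rises at least as fast as $\ln\theta_i$. This is a pointwise counterpart of the finding of \citet{PY} that higher tiers have greater dispersion on the log scale.

\paragraph{Nested Bundling.} An equilibrium has \term{nested bundling} if the allocations in its menu are totally ordered. Since a ladder is continuous, our nested menus contain lotteries. A menu has \term{no surcharges} if $U$ is supermodular. By \citet{T98}, this covers nested menus, separate sales, every submodular price list over bundles (such as mixed bundling of two goods at a discount), and all randomizations over these.

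\begin{proposition}\label{prop:nested}
If an equilibrium menu has no surcharges, then its ladder is nondecreasing, and the equilibrium is outcome-equivalent to one with nested bundling.
\end{proposition}

\paragraph{Vertical Learning.} An equilibrium has \term{vertical learning} if its types are totally ordered. To compare with \citet{PY}, suppose that all pairs of goods have the same correlation $\rho$. Let $\Sigma$ be the prior covariance matrix and $\sigma_k$ the standard deviations. For nonempty sets $A$ of goods, put
\[
s_k:=\frac{\mu_k}{\sigma_k},\qquad \tau_A:=\frac{\rho\sum_{j\in A}s_j}{1-\rho+\rho|A|}.
\]
Call the prior \term{generic} if $s_k\ne\tau_A$ whenever $k\notin A$. This is automatic when $\rho\le0$.

\begin{proposition}\label{prop:vertical}
Fix a generic prior with common correlation $\rho$. With the entropy cost and all sufficiently large $\kappa$, every equilibrium is outcome-equivalent to one with nested bundling. If $\rho>0$, every equilibrium has vertical learning. If $\rho<0$ and $\mu$ is not proportional to $\Sigma\one$, no equilibrium does.
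\end{proposition}

The last case shows the limit of the conclusion of \citet{PY}. Once the buyer receives the base good for sure, he learns only about the upgrades. With negative correlation, good news about them is bad news about the base good, and the curve of types bends backward. A linear signal cannot bend.

\subsection{Illustrative Examples}\label{sec:ex}

\paragraph{A Ladder with Two Tiers.} Let $V=\{0,1\}^2$ and take the entropy cost with $\kappa=1/\ln3$. Let $q(t)$ be the product distribution with means
\[
\theta_1(t)=\min\{e^t/4,\,1/2\},\qquad \theta_2(t)=\min\{e^t/2,\,3/4\},
\]
and let the prior be $F=\E[q(T)]$. The multiplier $\lambda=\kappa\ln(dF/dq(0))$ gives
\[
\Lambda(x)=\log_3\frac{3+3^{x_1}}{4}+\log_3\frac{1+3^{x_2}}{2},\qquad
x(t)=\Big(\log_3\frac{3\theta_1(t)}{1-\theta_1(t)},\ \log_3\frac{\theta_2(t)}{1-\theta_2(t)}\Big).
\]
Each virtual value is zero until the good is fully allocated and positive afterwards. So this is a ladder, and we have an equilibrium with revenue $3/4$. Types move along a ray from $(1/4,1/2)$ to $(3/8,3/4)$, where good 2 is fully allocated. They then move horizontally to $(1/2,3/4)$, where the buyer takes the grand bundle.

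\paragraph{A Ladder That Is Not Nested.} Take three goods and a prior with
\[
\mu=(2,2,1),\qquad \Sigma\ \text{ proportional to }\ \begin{pmatrix}1&0&-1\\0&1&1\\-1&1&3\end{pmatrix}.
\]
With the entropy cost and large $\kappa$, every equilibrium ladder first moves roughly in the direction $(3,1,1)$, until good 1 is fully allocated. It then moves roughly in the direction $(0,5,-1)$; see Appendix~\ref{app:vertical}. Good 3 is useful at first as a hedge for good 1, and it is later withdrawn. Thus the ladder is universal, whereas nesting is not.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The proof has three steps.
\begin{itemize}
\item[\textbf{Step 1.}] The buyer's optimality forces prices to follow a shadow price schedule.
\item[\textbf{Step 2.}] The seller's optimality forces types onto the ladder of that schedule.
\item[\textbf{Step 3.}] These conditions are sufficient, and they can be met.
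\end{itemize}
The regularity of $\Lambda$ and the two existence claims are proved in Appendix~\ref{app:main}.

\subsection{Optimal Learning}

\begin{lemma}\label{lem:buyer}
A plan for $M$ is optimal if and only if there is a continuous $\lambda$ such that $p\ge\Lambda(x)$ on $M$ and, almost surely under the plan, $p=\Lambda(x)$ and $q=q_\lambda(x)$.
\end{lemma}

\begin{proof}
Suppose $p\ge\Lambda(x)$ on $M$. Since $\E[q]=F$, the payoff from any plan is
\[
\int\lambda\,dF+\E\Big[\int(v\cdot x-\lambda)\,dq-c(q)-p\Big]\le\int\lambda\,dF,
\]
with equality exactly when $p=\Lambda(x)$ and $q=q_\lambda(x)$ almost surely. It therefore suffices to find one $\lambda$ and one plan that meet all the conditions.

Take the set $\mathcal L$ and the map $\mathcal S$ of Lemma~\ref{lem:reg}. Send $(\lambda,\nu)\in\mathcal L\times\Delta(M)$ to the set of pairs $(\mathcal S(\lambda,\nu_X),\nu')$, where $\nu_X$ is the marginal of $\nu$ on $X$ and $\nu'$ maximizes $\int(\Lambda(x)-p)\,d\nu'$. The Kakutani--Fan--Glicksberg theorem gives a fixed point $(\lambda,\nu)$. Add the constant $\max_M(\Lambda(x)-p)$ to $\lambda$. Then $p\ge\Lambda(x)$ on $M$, with equality $\nu$-almost surely, and $\int q_\lambda(x)\,d\nu=F$. So drawing $(x,p)$ from $\nu$ and setting $q=q_\lambda(x)$ is the required plan.
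\end{proof}

\subsection{Optimal Mechanisms}

Fix $\lambda$, and define
\[
\pi(x):=\Lambda(x)-\gamma(x),\qquad R(y,z):=\Lambda(y)-\Lambda(z)-\nabla\Lambda(z)\cdot(y-z).
\]
At shadow prices, $\pi(x)$ is the profit from selling $x$. The type $\nabla\Lambda(z)$ strictly prefers $z$ to every other allocation, and $R(y,z)$ is his \term{regret} from buying $y$ instead. On $X\times X$, $R(y,z)$ lies between two positive multiples of $|y-z|^2$.

\begin{lemma}\label{lem:ladder}
There is exactly one ladder. There is a constant $C$ such that, with $\omega(t):=C(1+|\dot x(t)|)$, for almost every $t$ and all $z\in X$,
\begin{equation}\label{eq:key}
\frac{d}{dt}R(x(t),z)\le\pi(x(t))-\pi(z)+\omega(t)\,R(x(t),z).
\end{equation}
Moreover, for some $\bar t\in[0,\infty]$, $\pi(x(t))$ is strictly increasing on $[0,\bar t)$ and $x(t)$ is constant from $\bar t$ on.
\end{lemma}

\begin{proof}
Existence is shown in Appendix~\ref{app:main}. Write $x=x(t)$ and $\theta=\theta(t)$. Condition \eqref{eq:L} gives $(\theta-\dot\theta)\cdot(x-z)\ge\gamma(x)-\gamma(z)$, which rearranges to
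\begin{equation}\label{eq:sub}
\dot\theta\cdot(x-z)\le\pi(x)-\pi(z)+R(z,x).
\end{equation}
Since $\Lambda$ is $C^3$, we have $\theta-\nabla\Lambda(z)=\nabla^2\Lambda(x)(x-z)+O(|x-z|^2)$. Also $\dot\theta=\nabla^2\Lambda(x)\dot x$. Hence
\[
\frac{d}{dt}R(x,z)=\big(\theta-\nabla\Lambda(z)\big)\cdot\dot x=\dot\theta\cdot(x-z)+O\big(|\dot x|\,|x-z|^2\big).
\]
Both $R(z,x)$ and $|x-z|^2$ are at most a constant times $R(x,z)$, so \eqref{eq:key} follows.

Let $z(\cdot)$ be another solution of \eqref{eq:L}, with types $\theta_z$. The derivative of $R(x(t),z(t))$ through its second argument is $\dot\theta_z\cdot(z-x)$. By \eqref{eq:sub} applied to $z(\cdot)$, this is at most $\pi(z)-\pi(x)+R(x,z)$. Adding \eqref{eq:key} gives
\[
\frac{d}{dt}R(x(t),z(t))\le(1+\omega(t))\,R(x(t),z(t)).
\]
By Gronwall's inequality, two solutions on an interval that agree at its left end coincide on it.

Finally, let $\bar t$ be the first time after which $x$ is constant, with $\bar t=\infty$ if there is none. If $\pi(x(\cdot))$ is not strictly increasing on $[0,\bar t)$, there are $s<t<\bar t$ such that $s$ maximizes it on $[s,t]$. Then \eqref{eq:key} with $z=x(s)$ and Gronwall's inequality show that $x$ is constant on $[s,t]$. Staying at $x(s)$ forever therefore solves \eqref{eq:L}. Uniqueness gives $\bar t\le s$, a contradiction.
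\end{proof}

The next lemma is the heart of the paper. It places no restriction on the dimension or regularity of the type distribution.

\begin{lemma}\label{lem:seller}
Suppose $\Lambda(0)=0$. Let $Q$ be any distribution on $X$, and let the buyer's type be $\nabla\Lambda(z)$ with $z\sim Q$. If no menu earns more than $\int\pi\,dQ$, then $Q$ is the law of $x(T)$.
\end{lemma}

\begin{proof}
Fix a continuous $f:X\to\R$ and numbers $\delta,\varepsilon>0$. Define
\[
a(t):=\exp\Big(-\int_0^t(1+\omega)\Big),\qquad k(t):=f(x(t))+\delta e^{t/2},\qquad g(t):=\E[k(t+T)].
\]
Then $g$ is $C^1$, $g-g'=k$, $g(t)\to\infty$, and $g(0)=\E[f(x(T))]+2\delta$.

\emph{The deviation.} For each $y\in X$ and $t\ge0$, the seller offers
\begin{align*}
\text{the allocation}\quad&(1-a(t))\,y+a(t)\,x(t)\\
\text{at the price}\quad&(1-a(t))\,\Lambda(y)+a(t)\,\Lambda(x(t))+\varepsilon\big(g(t)-g(0)\big).
\end{align*}
The option $t=0$ is $(0,0)$. Options with large $t$ are worse than this for every type, so we may delete them and obtain a compact menu.

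\emph{The buyer's response.} Up to a constant, the type $\nabla\Lambda(z)$ gets
\[
-(1-a(t))R(y,z)-a(t)R(x(t),z)-\varepsilon g(t).
\]
He therefore takes $y=z$ (irrelevant if $t=0$) and a $t$ that minimizes
\[
\ell(t):=a(t)R(x(t),z)+\varepsilon g(t).
\]
By \eqref{eq:key} and the definition of $a$, almost everywhere
\[
\ell'(t)\le a(t)\big[\pi(x(t))-\pi(z)\big]-a(t)R(x(t),z)+\varepsilon g'(t).
\]
The right side is continuous in $t$. It must be nonnegative at a minimizer, since otherwise $\ell$ would strictly decrease just to the right. So at the chosen $t$,
\begin{equation}\label{eq:foc}
a(t)\big[\pi(x(t))-\pi(z)\big]\ge a(t)R(x(t),z)-\varepsilon g'(t).
\end{equation}

\emph{The seller's gain.} By convexity of $\gamma$ and then \eqref{eq:foc}, her profit from this type exceeds $\pi(z)$ by at least
\[
a(t)\big[\pi(x(t))-\pi(z)\big]+\varepsilon\big(g(t)-g(0)\big)\ \ge\ a(t)R(x(t),z)+\varepsilon\big(k(t)-g(0)\big).
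\]
This is at least $\varepsilon\big(f_\varepsilon(z)-g(0)\big)$, where
\[
f_\varepsilon(z):=\min_{t\ge0}\Big\{\varepsilon^{-1}a(t)R(x(t),z)+f(x(t))+\delta e^{t/2}\Big\}.
\]
The deviation is unprofitable, so $\int f_\varepsilon\,dQ\le g(0)$.

Now let $\varepsilon\to0$. If $f_\varepsilon(z)$ stays bounded along a sequence, the minimizing $t$ stay bounded because of the term $\delta e^{t/2}$. Then $R(x(t),z)\to0$, and so $x(t)\to z$. Hence $\liminf f_\varepsilon(z)\ge f(z)$ for every $z$. Since $f_\varepsilon\ge\min f$, Fatou's lemma gives
\[
\int f\,dQ\le\E[f(x(T))]+2\delta.
\]
Let $\delta\to0$, and apply the result to both $f$ and $-f$.
\end{proof}

\subsection{Completion of the Proof of Theorem~\ref{thm:main}}

\paragraph{Necessity.} Take an equilibrium, and let $\lambda$ be given by Lemma~\ref{lem:buyer}. This gives (i). Let $Q$ be the law of the purchased allocation. The buyer who purchases $z$ has posterior $q_\lambda(z)$ and type $\nabla\Lambda(z)$, and the seller earns $\int\pi\,dQ$.

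Since $(0,0)\in M$, we have $\Lambda(0)\le0$. If $\Lambda(0)<0$, the seller could offer every $y\in X$ at the price $\Lambda(y)-\Lambda(0)$. Each type would keep his allocation and pay more. So $\Lambda(0)=0$, and Lemma~\ref{lem:seller} gives (ii). The last sentence of the theorem follows from Lemma~\ref{lem:ladder}.

\paragraph{Sufficiency.} Under (i) and (ii), the plan is optimal by Lemma~\ref{lem:buyer}. Consider any menu, with indirect utility $U$, and let $y(t)$ be an optimal allocation for type $\theta(t)$. The function $U(\theta(t))$ is locally absolutely continuous, with derivative $y(t)\cdot\dot\theta(t)$ almost everywhere. Integrating by parts, $\E[U(\theta(T))]=U(\theta(0))+\E[y(T)\cdot\dot\theta(T)]$. The menu's profit is therefore
\begin{equation}\label{eq:rev}
\E\big[\psi(T)\cdot y(T)-\gamma(y(T))\big]-U(\theta(0)).
\end{equation}
By \eqref{eq:L}, the first term is maximized by $y=x$. Always $U(\theta(0))\ge0$, and for $M$ we have $U(\theta(0))=0$ by (i), since $\theta(0)=\nabla\Lambda(0)$. So $M$ is optimal. Existence is proved in Appendix~\ref{app:main}. \qed

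\section{Discussions}\label{sec:disc}

\subsection{Vanishing Learning Costs}

When all signals are free, full learning is always an equilibrium \citep[Section 5.2]{PY}. One might expect cheap learning to approach it, with ladders that grow longer and fill the space of values. This does not happen.

\begin{proposition}\label{prop:limit}
Consider the bundling model.
\begin{itemize}
\item[(i)] For every cost function, every equilibrium, and every $\eta\in(0,1)$, the type lies with probability at least $1-\eta$ on a curve of length at most $3\|\mu\|_1/\eta$. The same holds for every weak limit of equilibrium type distributions.
\item[(ii)] Take equilibria for the costs $\kappa_nc$, where $\kappa_n\to0$, with indirect utilities $U_n$ and random types $\theta_n$. Then $\E[U_n(v)]-\E[U_n(\theta_n)]\to0$.
\item[(iii)] If in addition $F$ has a density and $U_n$ converges pointwise to a supermodular $U$, then the purchases $\nabla U(v)$ lie almost surely in a totally ordered set.
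\end{itemize}
\end{proposition}

If $K\ge2$ and $F$ has a density, part (i) shows that full learning is never a limit. The buyer ignores all but one dimension, however cheap information is. By part (ii), the menu makes what he ignores worthless in the limit. Part (iii) excludes the textbook solution for two independent uniform goods, which sells each good alone and the bundle at a discount \citep{MV06}.

\subsection{Many Buyers}

Let $n$ buyers compete for the $K$ goods of the bundling model. Their values are independent. Each has his own prior and cost function, and can learn about his own values only. The seller chooses an auction at the same time as they choose their signals.

Given the behavior of the others, buyer $j$ faces an interim menu $M^j$ of expected allocations and payments. A \term{rule} assigns each good, possibly at random, to at most one buyer. An equilibrium consists of menus $M^j$ and plans $P^j$ with three properties. Each $P^j$ is optimal for $M^j$. Some rule, as a function of the independent purchases, gives each buyer his purchased allocation in expectation over the others. And no Bayesian incentive compatible, interim individually rational mechanism earns more against the induced types.

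\begin{theorem}\label{thm:auction}
An equilibrium exists. Menus and plans $(M^j,P^j)_j$ form an equilibrium if and only if there are multipliers $\lambda^j$ with $\Lambda^j(0)=0$, paths $x^j$, and independent unit exponentials $T^j$ such that:
\begin{itemize}
\item[(i)] $p\ge\Lambda^j(x)$ on $M^j$, and $P^j$ is the law of $\big(q_{\lambda^j}(x^j(T^j)),\,x^j(T^j),\,\Lambda^j(x^j(T^j))\big)$;
\item[(ii)] $x^j(T^j)$ is buyer $j$'s expected allocation, given $T^j$, under a rule that maximizes virtual surplus. That is, good $k$ goes only to a buyer with the highest $\psi^j_k(T^j)$, is assigned if this is positive, and is kept if it is negative.
\end{itemize}
\end{theorem}

Each buyer thus bids a single number, however many goods are for sale, and the goods are allocated one by one as in \citet{M81}. The proof shows that competition acts on each buyer like a convex production cost, so that Theorem~\ref{thm:main} applies.

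\subsection{The Role of Smoothness}

Smoothness of the cost enters through \eqref{eq:key}, and some such assumption is needed. If full information is available for a small fixed fee, the buyer may simply buy it; compare Corollary 1 of \citet{PY}. Our assumptions also leave out costs that depend only on the distribution of posterior means, as in \citet{RRS}, where the shadow price schedule need not be $C^3$. We do not know whether Theorem~\ref{thm:main} holds for all such costs. Nor do we claim that the equilibrium is unique, or identify which one-dimensional distribution is selected as costs vanish.

\section{Conclusion}\label{sec:concl}

We have characterized all equilibria of a multiproduct screening game in which the buyer can learn anything at a smooth cost. His information is always one-dimensional, and the seller's mechanism maximizes virtual surplus along a ladder. Nested bundling and vertical learning are properties of the ladder's shape, and they hold under further conditions. The complexity of multidimensional screening and of multi-good auctions therefore depends on where private information comes from. In our model, where it is bought in anticipation of the mechanism, that complexity does not arise.

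\appendix
\section{Proofs}\label{app}

\subsection{Remaining Steps for Theorem~\ref{thm:main}}\label{app:main}

We give $C(V)$ the supremum norm and spaces of distributions the weak topology. Adding a constant to $\lambda$ subtracts it from $\Lambda$ and leaves $q_\lambda$ unchanged.

\begin{lemma}\label{lem:reg}
Assume (C1) or (C2).
\begin{itemize}
\item[(a)] The maximizer $q_\lambda(x)$ in \eqref{eq:shadow} is unique, has support $V$, and has mean $\nabla\Lambda(x)$. The function $\Lambda$ is $C^3$ with positive definite Hessian. Each of $q_\lambda(x)$, $\Lambda(x)$, $\nabla\Lambda(x)$, and $\nabla^2\Lambda(x)$ is continuous in $(\lambda,x)$.
\item[(b)] There are a nonempty compact convex set $\mathcal L\subset C(V)$ and a continuous map $\mathcal S:\mathcal L\times\Delta(X)\to\mathcal L$ such that $\mathcal S(\lambda,Q)=\lambda$ implies $\int q_\lambda(x)\,dQ=F$.
\end{itemize}
\end{lemma}

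\begin{proof}
Fix $v_0\in V$.

\emph{Case (C1).} The function $r:=(\varphi')^{-1}:\R\to(0,\infty)$ is onto and $C^2$, with $r'>0$. Define $\eta(x)$ by
\[
\int r\big(v\cdot x-\lambda(v)-\eta(x)\big)\,dF=1.
\]
By the implicit function theorem, $\eta$ is $C^2$ in $x$ and continuous in $(\lambda,x)$. Pointwise maximization shows that the integrand is the density of the unique maximizer. By the envelope theorem, $\nabla\Lambda=\int v\,r\,dF$, which is $C^2$. Differentiating again gives
\[
\nabla^2\Lambda=\int(v-\bar v)(v-\bar v)^\top r'\,dF,\qquad \bar v:=\frac{\int v\,r'\,dF}{\int r'\,dF}.
\]
This is positive definite because $V$ is not contained in a hyperplane. Part (a) follows.

Let $\mathcal L$ be the functions that vanish at $v_0$ and have Lipschitz constant at most $\max_X|x|$. Given $(\lambda,Q)$, define $\tilde\lambda(v)$ by
\[
\int r\big(v\cdot x-\tilde\lambda(v)-\eta(x)\big)\,Q(dx)=1,
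\]
and set $\mathcal S(\lambda,Q):=\tilde\lambda-\tilde\lambda(v_0)$. Since $r$ is strictly increasing, $\tilde\lambda$ has the required Lipschitz constant and depends continuously on $(\lambda,Q)$. Suppose $\tilde\lambda=\lambda+b$ for a constant $b$. Integrating the last display against $F$ and comparing with the definition of $\eta$ forces $b=0$. The display then says that the posteriors average to $F$.

\emph{Case (C2).} By Theorem 26.5 of \citet{R70}, the gradient of a strictly convex, essentially smooth function is a bijection between the interiors of its domain and its conjugate's domain. Here the conjugate is finite everywhere. With the inverse function theorem, $\nabla c$ is a $C^2$ diffeomorphism from the interior of $\Delta(V)$ onto $\R^V$ modulo constants. The map $x\mapsto(v\cdot x)_{v\in V}$ is injective modulo constants, so (a) follows.

For (b), let $\mathcal S(\lambda,Q)$ minimize $J(\lambda'):=\int\Lambda_{\lambda'}\,dQ+\int\lambda'\,dF$ subject to $\lambda'(v_0)=0$. On this subspace $J$ is strictly convex. It is invariant to adding constants, and its gradient is $F-\int q_{\lambda'}(x)\,dQ$. With $B:=\max_{V\times X}|v\cdot x|$, we have $J(0)\le B$ and
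\[
J(\lambda')\ge\int\lambda'\,d(F-q)-c(q)-B\quad\text{for every } q.
\]
Letting $q$ range over a small ball around $F$ shows that the minimizer exists and lies in a ball $\mathcal L$ that does not depend on $Q$. It is continuous in $Q$ by the maximum theorem.
\end{proof}

We construct ladders in discrete time. Given a step $h>0$, a multiplier $\lambda_h$, and points $x_0=0,x_1,x_2,\dots$ of $X$, put
\[
\theta_m:=\nabla\Lambda_h(x_m),\qquad \psi_m:=\theta_{m-1}-\frac{\theta_m-\theta_{m-1}}{h}.
\]
Define step functions $x^h(t):=x_{\lceil t/h\rceil}$ and $\psi^h(t):=\psi_{\lceil t/h\rceil}$ for $t>0$.

\begin{lemma}\label{lem:compact}
Let $h\to0$ and $\lambda_h\to\lambda$. Suppose that, for each $h$, there is a function $\gamma_h\ge0=\gamma_h(0)$ such that $x_m$ maximizes $\psi_m\cdot y-\gamma_h(y)$ over $X$ for all $m\ge1$. Then, along a subsequence, $x^h$ converges locally uniformly to a path $x$, and $\psi^h$ converges weakly in $L^2(e^{-t}dt)$ to its virtual value $\psi$.
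\end{lemma}

\begin{proof}
Write $\Delta$ for the change from $m-1$ to $m$. Comparing $x_m$ with $x_{m-1}$ gives $\psi_m\cdot\Delta x\ge\Delta\gamma_h$. By convexity of $\Lambda_h$,
\[
h^{-1}\Delta\theta\cdot\Delta x\le\theta_{m-1}\cdot\Delta x-\Delta\gamma_h\le\Delta\Lambda_h-\Delta\gamma_h.
\]
The right side telescopes, and its partial sums are at most $\max_X\Lambda_h-\Lambda_h(0)$. The Hessians of the $\Lambda_h$ are uniformly bounded above and below on $X$. So $\sum_m|\Delta x|^2/h$ and $\sum_m|\Delta\theta|^2/h$ are bounded uniformly in $h$.

The piecewise linear interpolations of $x_m$ and $\theta_m$ therefore have derivatives bounded in $L^2(0,\infty)$. Along a subsequence, they converge locally uniformly and their derivatives converge weakly. The step functions are within $O(\sqrt h)$ of the interpolations, and the limits satisfy $\theta=\nabla\Lambda(x)$.
\end{proof}

\paragraph{Existence of a Ladder.} Given $\lambda$ and $h$, define recursively
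\begin{equation}\label{eq:scheme}
x_m:=\argmax_{y\in X}\big\{(1+h)\,\theta_{m-1}\cdot y-\Lambda(y)-h\gamma(y)\big\}.
\end{equation}
The objective is strictly concave. Its optimality condition says that $x_m$ maximizes $\psi_m\cdot y-\gamma(y)$, so Lemma~\ref{lem:compact} applies. For every measurable $y:[0,\infty)\to X$,
\[
\int_0^\infty e^{-t}\big[\psi^h\cdot(x^h-y)-\gamma(x^h)+\gamma(y)\big]\,dt\ge0.
\]
In $L^2(e^{-t}dt)$, $x^h$ converges strongly and $\psi^h$ weakly, so the inequality passes to the limit. Since $y$ is arbitrary, \eqref{eq:L} holds.

\paragraph{Existence of an Equilibrium.} Fix $h$. Each $x_m$ in \eqref{eq:scheme} is continuous in $\lambda$, and hence so is the law $Q^h_\lambda$ of $x^h(T)$. Schauder's theorem gives $\lambda_h\in\mathcal L$ with $\mathcal S(\lambda_h,Q^h_{\lambda_h})=\lambda_h$. Thus $\E[q_{\lambda_h}(x^h(T))]=F$.

Let $h\to0$ along a sequence with $\lambda_h\to\lambda$. As in the last paragraph, a subsequence of $x^h$ converges to the ladder of $\Lambda$. By continuity, $\E[q_\lambda(x(T))]=F$. Add a constant to $\lambda$ so that $\Lambda(0)=0$, and let $M$ be the closure of $\{(x(t),\Lambda(x(t))):t\ge0\}$. Then (ii) defines a plan for $M$, and (i) holds. \qed

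\subsection{Proof of Proposition~\ref{prop:tier}}

In the bundling model, \eqref{eq:L} says that $\psi_k\le0$ where $x_k<1$ and $\psi_k\ge0$ where $x_k>0$. Each $\partial_k\Lambda$ is positive by Lemma~\ref{lem:reg}, and so is bounded away from zero on $X$. This gives the two implications.

It also shows that $|\dot\theta|$ is bounded away from zero while $x(t)\ne\one$. Since $\dot\theta$ is square integrable, the ladder reaches $\one$. Staying there solves \eqref{eq:L}, so it stays.

Under symmetry, restrict $\mathcal L$ to symmetric functions in the existence proof. The maximizers in \eqref{eq:scheme} are unique and hence lie on the diagonal, and $\mathcal S$ preserves symmetry. The limit ladder lies on the diagonal as well. \qed

\subsection{Proof of Proposition~\ref{prop:nested}}

We prove a version for sequences, which we also need for Proposition~\ref{prop:limit}.

\begin{lemma}\label{lem:order}
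In the bundling model, take a sequence of equilibria, possibly for different costs, such that $U_n$ converges pointwise to a supermodular $U$. Suppose $s_n\le t_n$ and
\[
(\theta_n(s_n),x_n(s_n))\to(\theta',x'),\qquad(\theta_n(t_n),x_n(t_n))\to(\theta'',x'').
\]
If $U$ is differentiable at $\theta''$, then $x'\le x''$.
\end{lemma}

\begin{proof}
The $U_n$ are convex with subgradients in $[0,1]^K$. So they converge locally uniformly, and limits of their subgradients are subgradients of $U$.

Suppose $x'\not\le x''$, and let $B:=\{k:x''_k<1\}$. Let $u_n$ be the last time in $[s_n,t_n]$ at which $x_{n,k}=1$ for some $k\in B$, with $u_n:=s_n$ if there is none. Along a subsequence, $(\theta_n(u_n),x_n(u_n))\to(\theta^\circ,x^\circ)$. Then $x^\circ\in\partial U(\theta^\circ)$, and $x^\circ\not\le x''$ in either case. By Proposition~\ref{prop:tier}, $\theta_{n,k}$ increases on $[u_n,t_n]$ for $k\in B$. Hence $\theta^\circ_k\le\theta''_k$ for $k\in B$.

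So $w:=\theta^\circ\vee\theta''$ exceeds $\theta''$ only in coordinates where $x''_k=1$. It follows that $U(w)=U(\theta'')+\one\cdot(w-\theta'')$, and that every subgradient at $w$ is a subgradient at $\theta''$. Thus $\nabla U(w)=x''$.

By supermodularity and convexity, each right partial derivative of $U$ is nondecreasing in all arguments. Therefore
\[
x^\circ_k\le\partial_k^+U(\theta^\circ)\le\partial_k^+U(w)=x''_k\quad\text{for all } k,
\]
a contradiction.
\end{proof}

In an equilibrium, each type $\theta(t)$ has a unique optimal option, by Theorem~\ref{thm:main}(i) and the strict convexity of $\Lambda$. So $U$ is differentiable at $\theta(t)$. Lemma~\ref{lem:order}, applied to a constant sequence, shows that the ladder is nondecreasing. By Theorem~\ref{thm:main}, deleting the options off the ladder leaves an equilibrium with the same plan. \qed

\subsection{Proof of Proposition~\ref{prop:vertical}}\label{app:vertical}

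With the entropy cost, $dq_\lambda(x)/dq_\lambda(z)=e^{O(1/\kappa)}$ uniformly over $v$, $\lambda$, and $x,z\in X$. In equilibrium, $F$ is an average of the $q_\lambda(z)$, so also $dq_\lambda(x)/dF=e^{O(1/\kappa)}$. Hence, as $\kappa\to\infty$,
\[
\nabla\Lambda\to\mu,\qquad \kappa\nabla^2\Lambda\to\Sigma,
\]
uniformly on $X$ and over all equilibria.

For a nonempty set $A$ of goods, the \emph{$A$-motion} holds the other coordinates fixed and sets $\dot x_A=(\nabla^2\Lambda)_{AA}^{-1}\theta_A$. This makes $\psi_A=0$. Let $d^A$ equal $\Sigma_{AA}^{-1}\mu_A$ on $A$ and zero elsewhere. Along the $A$-motion, uniformly,
\begin{equation}\label{eq:motion}
\dot x/\kappa\to d^A,\qquad \dot\theta\to\Sigma d^A,\qquad \psi\to\mu-\Sigma d^A.
\end{equation}
With a common correlation, direct calculation gives
\begin{align*}
d^A_k&=\frac{s_k-\tau_A}{(1-\rho)\sigma_k}&&\text{for } k\in A,\\
(\Sigma d^A)_k&=\sigma_k\tau_A,\qquad(\mu-\Sigma d^A)_k=\sigma_k(s_k-\tau_A)&&\text{for } k\notin A.
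\end{align*}

For a proper subset $B$ of the goods, let $\tau(B)$ be the unique solution of
\[
(1-\rho)\tau=\rho\sum_{k\notin B}(s_k-\tau)^+,
\]
and let $A(B):=\{k\notin B:s_k>\tau(B)\}$. The solution is unique because $\rho<1$ and $1+\rho(K-1)>0$. The set $A(B)$ is nonempty, and $\tau(B)=\tau_{A(B)}$ has the sign of $\rho$. If $\rho>0$, then $\tau(B)$ weakly falls as $B$ grows.

Start at $x=0$ with $B=\varnothing$. Follow the $A(B)$-motion until some goods reach $1$, add them to $B$, and repeat. On reaching $\one$, stay there. We check \eqref{eq:L} for large $\kappa$, using \eqref{eq:motion} and strict inequalities.
\begin{itemize}
\item Goods in $A(B)$ have $\psi_k=0$ and $\dot x_k>0$.
\item Every good with $x_k>0$ has $s_k>\tau(B)$. This is clear if $\rho\le0$. If $\rho>0$, it held when the good first moved, and $\tau(B)$ has not risen since. In particular, goods in $B$ have $\psi_k>0$.
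\item The remaining goods therefore have $x_k=0$. By genericity they have $s_k<\tau(B)$, so $\psi_k<0$.
\end{itemize}
By uniqueness, this nondecreasing path is the ladder, which proves the first claim.

Along it, $\dot\theta_k=\theta_k>0$ for $k\in A(B)$. For the other goods, $\dot\theta_k$ has the sign of $\rho$ if $\rho\ne0$. So learning is vertical when $\rho>0$.

When $\rho<0$, the first motion involves all goods and has direction close to $\Sigma^{-1}\mu$. If this is not proportional to $\one$, the goods do not reach $1$ together. In the second motion, some expected values then strictly fall while others strictly rise. \qed

\paragraph{The Second Example of Section~\ref{sec:ex}.} The limits \eqref{eq:motion} hold for any $\Sigma$. For the displayed matrix, $d^{\{1,2,3\}}=(3,1,1)$, so the first motion ends near $(1,1/3,1/3)$. Next, $d^{\{2,3\}}=(0,5/2,-1/2)$, and the first coordinate of $\mu-\Sigma d^{\{2,3\}}$ is $3/2>0$. So the $\{2,3\}$-motion solves \eqref{eq:L} for a while, and by uniqueness it continues the ladder. Rescaling $\Sigma$ changes only the speed.

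\subsection{Proof of Proposition~\ref{prop:limit}}

\paragraph{Part (i).} By \eqref{eq:rev}, revenue equals $\sum_k\E[\psi_k(T)^+]$, and it is at most the total surplus $\|\mu\|_1$. Integration by parts gives $\E[\psi(T)]=\theta(0)\ge0$. So $\E\|\psi(T)\|_1\le2\|\mu\|_1$, and
\[
\int_0^\infty e^{-t}\|\dot\theta(t)\|_1\,dt\le3\|\mu\|_1.
\]
The part of the curve with $t\le\ln(1/\eta)$ thus has length at most $3\|\mu\|_1/\eta$ and probability at least $1-\eta$.

Given a weakly convergent sequence of type distributions, a subsequence of these curves, parametrized by length, converges uniformly to a curve with the same bound. By the portmanteau theorem, every closed neighborhood of that curve has limit probability at least $1-\eta$. Hence so does the curve.

\paragraph{Part (ii).} Partition $V$ into finitely many cells of diameter at most $\varepsilon$. Consider the signal that reports the true cell with probability $1-\varepsilon$, and otherwise reports a cell drawn independently from the prior. Its posteriors have densities bounded above and away from zero, so it has a finite cost $\kappa_nc_\varepsilon$. It also has $\E|v-\theta|=O(\varepsilon)$. The $U_n$ are convex and uniformly Lipschitz, so optimality of the buyer's signal gives
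\[
0\le\E[U_n(v)]-\E[U_n(\theta_n)]\le O(\varepsilon)+\kappa_nc_\varepsilon.
\]
Let $n\to\infty$ and then $\varepsilon\to0$.

\paragraph{Part (iii).} Along a subsequence, the joint law of values, type, and allocation converges to that of some $(v,\theta,x)$. Then $v\sim F$, $x\in\partial U(\theta)$, and $\E[v\mid\theta]=\theta$. By (ii), $\E[U(v)]=\E[U(\theta)]$.

For any measurable selection $y(\theta)\in\partial U(\theta)$, the nonnegative variable $U(v)-U(\theta)-y(\theta)\cdot(v-\theta)$ has mean zero. So $y(\theta)\in\partial U(v)=\{\nabla U(v)\}$ almost surely. Taking the lexicographically largest and smallest selections, we see that almost surely $U$ is differentiable at $\theta$ and $x=\nabla U(v)$.

Take two points in the support of $(\theta,x)$ at which $U$ is differentiable. Each is a limit of points on the ladders, and along a subsequence one always precedes the other. By Lemma~\ref{lem:order}, their allocations are ordered. \qed

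\subsection{Proof of Theorem~\ref{thm:auction}}

\paragraph{Competition as a Production Cost.} Suppose the buyers have independent integrable scores $\beta^j\in\R^K$, and a rule $\xi=(\xi^j)_j$ maximizes $\sum_j\beta^j\cdot\xi^j$ almost surely. Put $N^j_k:=\max\{0,\max_{l\ne j}\beta^l_k\}$. Given buyer $j$'s own information, his expected allocation $z$ satisfies
\[
\Pr(N^j_k<b)\le z_k\le\Pr(N^j_k\le b)\quad\text{at } b=\beta^j_k.
\]
Define $\gamma^j(y):=\sum_k\int_0^{y_k}G^j_k(u)\,du$, where $G^j_k$ is the quantile function of $N^j_k$. This function is continuous, convex, and nonnegative on $[0,1]^K$, with $\gamma^j(0)=0$. The inequalities say that
\begin{equation}\label{eq:score}
z\in\argmax_{y\in[0,1]^K}\{\beta^j\cdot y-\gamma^j(y)\}.
\end{equation}

\paragraph{Sufficiency.} The plans are optimal by Lemma~\ref{lem:buyer}. Averaging the rule in (ii) over the $T^j$, given the purchases, yields a rule that depends only on the purchases. By \eqref{eq:rev}, any mechanism with interim allocations $y^j$ earns at most $\sum_j\E[\psi^j\cdot y^j]$. By (ii), this is at most $\sum_j\E[\psi^j\cdot x^j]$, which is the revenue from the candidate equilibrium.

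\paragraph{Necessity, Step 1: Scores.} Take an equilibrium, with rule $\xi$ and revenue $\Pi=\sum_j\Pi^j$. By Lemma~\ref{lem:buyer}, buyer $j$'s purchase $z^j\sim Q^j$ and his type $\nabla\Lambda^j(z^j)$ determine each other. We view interim allocations as elements of $E:=\prod_jL^\infty(Q^j;\R^K)$. The equilibrium one is $x$, where $x^j(z)=z$.

Let $\mathcal B\subset E$ be the interim allocations of all rules. Let $\mathcal I$ be the set of pairs $(y,r)$ such that each $y^j$ takes values in $[0,1]^K$ and is incentive compatible and individually rational, with payments whose total expectation is at least $r$. Both sets are convex. The constant allocation $1/(2n)$ is interior to $\mathcal B$, and it is implementable at price zero.

By the seller's optimality, $\mathcal I$ is disjoint from $\mathcal B\times(\Pi,\infty)$. Separate these sets. Because of the interior point just found, the coefficient on revenue cannot be zero. We obtain a continuous linear functional $\Phi$ on $E$ with
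\begin{equation}\label{eq:sep}
r-\Pi\le\Phi(y-x)\ \text{ on }\mathcal I,\qquad \Phi(y-x)\le0\ \text{ on }\mathcal B.
\end{equation}
By \citet{YH}, $\Phi(y)=\sum_j\int\beta^j\cdot y^j\,dQ^j+\Phi_s(y)$, where $\beta^j\in L^1(Q^j;\R^K)$ and $\Phi_s$ is singular. That is, there are sets $A^j_m$ with $Q^j(A^j_m)\to0$ as $m\to\infty$ such that, for each $m$, $\Phi_s(y)$ depends only on the restrictions of the $y^j$ to $A^j_m$. We make two claims.

First, $\xi$ maximizes $\sum_j\beta^j\cdot\xi^j$ almost surely. To see this, take any rule, with interim allocation $y$. Modify it to agree with $\xi$ whenever $z^j\in A^j_m$ for some $j$. The new interim allocations equal $x^j$ on $A^j_m$, so $\Phi_s$ does not distinguish them from $x$. They converge to $y$ boundedly and in measure. So \eqref{eq:sep} gives $\sum_j\int\beta^j\cdot(y^j-x^j)\,dQ^j\le0$.

Second, $\Phi_s(y-x)\le0$ if $y$ differs from $x$ only for one buyer $j$ and $y^j$ takes values in $[0,1]^K$. To see this, use the rule that gives $y^j(z^j)$ to buyer $j$ and nothing to the others when $z^j\in A^j_m$, and follows $\xi$ otherwise. The other buyers' interim allocations change by at most $Q^j(A^j_m)$, uniformly. So the value of $\Phi$ at the change in interim allocations tends to $\Phi_s(y-x)$, and \eqref{eq:sep} applies.

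By \eqref{eq:sep} and the second claim, every incentive compatible, individually rational mechanism for buyer $j$ alone, with allocation $y^j$ and revenue $r^j$, satisfies
\begin{equation}\label{eq:one}
r^j-\Pi^j\le\int\beta^j\cdot(y^j-x^j)\,dQ^j.
\end{equation}

\paragraph{Necessity, Step 2: Ladders.} By the first claim and \eqref{eq:score}, the right side of \eqref{eq:one} is at most $\int(\gamma^j(y^j)-\gamma^j(x^j))\,dQ^j$. So $(M^j,P^j)$ is an equilibrium of the one-buyer game with production cost $\gamma^j$. Theorem~\ref{thm:main} gives (i), with $x^j(\cdot)$ a ladder for $\gamma^j$.

\paragraph{Necessity, Step 3: Virtual Values.} Fix a buyer, drop his index, and regard $\beta$ as a function of $t$. We claim that, for every measurable $y:[0,\infty)\to[0,1]^K$,
\begin{equation}\label{eq:psibeta}
\E[\psi\cdot(y-x)]\le\E[\beta\cdot(y-x)].
\end{equation}
Summing over buyers and using the first claim of Step 1 then shows that $\xi$ maximizes expected virtual surplus, which gives (ii).

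From $\bar t$ on, $\psi$, $\beta$, and $x$ are constant, so we may take $y$ constant there. Before $\bar t$, $\theta$ is injective, so $\dot\theta$ exists and is nonzero on a dense set. By approximation, we may therefore assume that $y$ is a step function with values $b_0,\dots,b_N$ and jumps at times $0<t_1<\dots<t_N<\bar t$ where $\dot\theta(t_i)\cdot(b_i-b_{i-1})\ne0$.

Choose affine functions $\ell_i$ with gradients $b_i$ such that $\ell_0(\theta(0))=0$ and $\ell_i=\ell_{i-1}$ at $\theta(t_i)$. Follow $\ell_i$ along the $i$th piece of the curve. Near $t_i$, the difference $\ell_i-\ell_{i-1}$ changes sign exactly at $t_i$. So there we are following either $\max\{\ell_{i-1},\ell_i\}$ or $\min\{\ell_{i-1},\ell_i\}$. Smooth each such kink on a scale $\delta$, keeping the gradient on the segment $[b_{i-1},b_i]$. This gives values $w(t)$ and gradients $y_\delta(t)\in[0,1]^K$, with $w(0)=0$ and $y_\delta\to y$ almost everywhere as $\delta\to0$.

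The profit $\pi$ is continuous and strictly increasing along the ladder. Hence each point in the closure of the curve has a neighborhood in which a single smooth formula for $w$ applies. By compactness, there is a constant $C_\delta$ such that
\[
\big|w(s)-w(t)-y_\delta(t)\cdot(\theta(s)-\theta(t))\big|\le C_\delta|\theta(s)-\theta(t)|^2\quad\text{for all } s,t.
\]
The equilibrium utilities $u(t):=\theta(t)\cdot x(t)-\Lambda(x(t))$ have $u(0)=0$ and satisfy, for some $c_0>0$,
\[
u(s)-u(t)-x(t)\cdot(\theta(s)-\theta(t))=R(x(t),x(s))\ge c_0|\theta(s)-\theta(t)|^2.
\]
So for small $\varepsilon$, the allocation $(1-\varepsilon)x+\varepsilon y_\delta$ with utilities $(1-\varepsilon)u+\varepsilon w$ is incentive compatible. These utilities are at least
\[
(1-\varepsilon)c_0|\theta(t)-\theta(0)|^2-O(\varepsilon)|\theta(t)-\theta(0)|\ \ge\ -O(\varepsilon^2),
\]
so a lump-sum rebate of order $\varepsilon^2$ restores individual rationality. By \eqref{eq:rev} and \eqref{eq:one},
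\[
\varepsilon\,\E[\psi\cdot(y_\delta-x)]-O(\varepsilon^2)\le\varepsilon\,\E[\beta\cdot(y_\delta-x)].
\]
Dividing by $\varepsilon$, and letting $\varepsilon\to0$ and then $\delta\to0$, proves \eqref{eq:psibeta}.

\paragraph{Existence.} Fix $h>0$. Let $\mathcal B_h$ be the set of interim allocations $(x^j_m)_{j,\,m\ge1}$ of rules that depend only on the indices $\lceil T^j/h\rceil$. It is convex, and compact in the product topology. Given multipliers $\lambda^j\in\mathcal L^j$ and $x\in\mathcal B_h$, set $x^j_0=0$ and define $x^{j,h}$ and $\psi^{j,h}$ as before Lemma~\ref{lem:compact}.

Send $((\lambda^j)_j,x)$ to the set of pairs $((\tilde\lambda^j)_j,y)$ such that $\tilde\lambda^j$ is $\mathcal S^j$ evaluated at $\lambda^j$ and the law of $x^{j,h}(T^j)$, and $y$ maximizes $\sum_j\E[\psi^{j,h}\cdot y^{j,h}]$ over $\mathcal B_h$. The Kakutani--Fan--Glicksberg theorem gives a fixed point. At this point, each buyer's posteriors average to his prior, and $x$ comes from a rule that maximizes $\sum_j\psi^{j,h}\cdot\xi^j$ almost surely. By \eqref{eq:score}, each buyer satisfies the hypothesis of Lemma~\ref{lem:compact}.

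Let $h\to0$ along a subsequence on which the multipliers converge, the conclusions of Lemma~\ref{lem:compact} hold, and the rules converge weakly in $L^2$. The limit paths $x^j$ are the interim allocations of the limit rule, and the posteriors still average to the priors. For the interim allocation $y$ of any rule, the inequality
\[
\sum_j\E[\psi^{j,h}\cdot(x^{j,h}-y^j)]\ge0
\]
passes to the limit. So the limit rule maximizes virtual surplus. Normalize $\Lambda^j(0)=0$, and let $M^j$ be the closure of $\{(x^j(t),\Lambda^j(x^j(t))):t\ge0\}$. Then (i) and (ii) hold. \qed

\end{document}
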